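\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sw}{\mathsf w}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Partial regularity for NSE in four and higher dimensions]{Partial regularity for the Navier--Stokes equations: a squared logarithm in dimension four, and failure in higher dimensions}
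\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singular set of a suitable weak solution of the Navier--Stokes equations in dimension $d=3$ or $4$ has zero parabolic Hausdorff measure for the gauge $r^{d-2}\log^2(1/r)$, and more generally under an integral condition on the gauge. In $\bR^4$, every datum of finite energy has a Leray--Hopf solution with the same property. For $d\ge5$ partial regularity is false: we construct suitable weak solutions with a smooth force whose singular sets have positive Lebesgue measure.
\end{abstract}

\subjclass[2020]{35Q30, 76D03, 76D05}
\keywords{Navier--Stokes equations, partial regularity, Hausdorff measure, vortex rings}

\maketitle

\section{Introduction}

This paper is about the size of the singular set for the system
\begin{equation}\label{ns}
u_t+u\cdot\nabla u-\Delta u+\nabla p=f,\qquad \nabla\cdot u=0
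\end{equation}
in $Q_T=\Omega\times(0,T)$, where $\Omega\subset\bR^d$ is open. A distributional solution $(u,p)$ is a \emph{suitable weak solution} if
\[
u\in L_\infty(0,T;L_2(\Omega))\cap L_2(0,T;W^1_2(\Omega))\cap L_{3,\rm loc}(Q_T),\qquad p\in L_{3/2}(Q_T),
\]
and the local energy inequality
\begin{equation}\label{lei}
(\partial_t-\Delta)\frac{|u|^2}2+|\nabla u|^2+\nabla\cdot\Big(\frac{|u|^2}2u+pu\Big)\le f\cdot u
\end{equation}
holds in the sense of distributions. The $L_3$ condition is automatic for $d\le4$. A point is \emph{regular} if $u$ is essentially bounded near it. The remaining points form the relatively closed \emph{singular set} $S$. We write $\cP^h$ for the parabolic Hausdorff measure with gauge $h$, and $\cP^k$ when $h(r)=r^k$.

In three dimensions, following Scheffer \cite{Sch77}, Caffarelli, Kohn, and Nirenberg \cite{CKN} proved that $\cP^1(S)=0$. Choe and Lewis \cite{CL} obtained the gauge $r|\log r|^a$ for $a<3/44$. The range became $a<1/6$ in \cite{CY} and $a<27/113$ in \cite{RWW}. The strongest result we know is that of Lei and Ren \cite{LR}, who reached $a=1$ and remarked that their method allows a further triple logarithm. For the box dimension, see \cite{LCR} and its references. By the recent construction of OpenAI, simplified in \cite{LR26}, the set $S$ can be nonempty when $f$ is smooth.

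In four dimensions the energy only just controls the cubic term in \eqref{lei}. After work of Scheffer \cite{Sch78} and of Dong and Du \cite{DD}, Dong and Gu \cite{DG} proved that $\cP^2(S)=0$ for suitable weak solutions with $f\in L_{6,\rm loc}$. Wang and Wu \cite{WW} gave an independent proof of this estimate for $S$. It is not known whether suitable weak solutions exist for general data in $\bR^4$, but Wu \cite{Wu} constructed weak solutions with $\cP^2(S)<\infty$. Dong and Gu asked whether their theorem has an analogue for $d\ge5$.

We strengthen these Hausdorff measure estimates and answer that question. Call a nonincreasing function $g:(0,1]\to[1,\infty)$ \emph{admissible} if
\begin{equation}\label{adm}
g(r/2)\le2g(r)\qquad\text{and}\qquad\int_0^1\frac{dr}{r\sqrt{g(r)}}=\infty .
\end{equation}
Near $r=0$ one may take $g=|\log r|^2$ or $g=(|\log r|\log|\log r|)^2$.

\begin{theorem}\label{thm1}
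Let $d\in\{3,4\}$ and $f\in L_{q,\rm loc}(Q_T)$ with $q>(d+2)/2$. Let $(u,p)$ be a suitable weak solution of \eqref{ns} in $Q_T$. Then for every admissible $g$,
\[
\cP^h(S)=0,\qquad h(r)=r^{d-2}g(r).
\]
In particular, this holds for $h(r)=r^{d-2}\log^2(1/r)$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $a\in L_2(\bR^4)$ and $f\in(L_{3/2}\cap L_{q,\rm loc})(\bR^4\times(0,T))$, $q>3$, be divergence free. Then \eqref{ns} has a Leray--Hopf solution with $u(\cdot,0)=a$ whose singular set satisfies $\cP^h(S)=0$ for $h(r)=r^2g(r)$ and every admissible $g$. In particular, $\cP^2(S)=0$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $d\ge5$, let $\Omega\subset\bR^d$ be bounded and open, and let $Z\subset(0,T)$ be nonempty, compact, and nowhere dense. There are $f\in C^\infty(\overline{Q_T})$ and a suitable weak solution of \eqref{ns} in $Q_T$, satisfying \eqref{lei} with equality, such that
\[
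S=\Omega\times Z .
\]
Moreover, for any given $k$, the quantity
\begin{equation}\label{norm}
\sup_t\|u(t)\|_{L_2(\Omega)}+\|\nabla u\|_{L_2(Q_T)}+\|u\|_{L_3(Q_T)}+\|p\|_{L_{3/2}(Q_T)}+\|f\|_{C^k(\overline{Q_T})}
\end{equation}
can be made arbitrarily small.
\end{theorem}

Taking for $Z$ a fat Cantor set, we see that $S$ can fill any proportion less than one of $Q_T$. The scale-invariant integrals of $|\nabla u|^2$, $|u|^3$, and $|p|^{3/2}$ tend to zero at Lebesgue points, so the usual $\epsilon$-regularity criteria also fail for $d\ge5$.

As in \cite{CL,LR}, we gain logarithms by studying the dissipation in shrinking neighborhoods of $S$. Those arguments use the room between $3$ and the energy exponent $10/3$, which is absent when $d=4$. Our main new tool is Lemma \ref{sum}, a Carleson-type bound for the cubic flux summed over scales. With it we show that each scale, at which the Reynolds number is at most $\Lambda$, removes on average a fraction of order $1/\Lambda$ of the dissipation near $S$. The choice $\Lambda\sim\sqrt g$ leads to \eqref{adm}. We also use some known devices: the removal of a mollified flow, as in \cite{V}; a commutator of the type in \cite{CET}; and Hedberg's way of splitting a sum over scales \cite{H}.

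Theorem \ref{thm3} comes from a scaling observation. A vortex of size $\ell$ and speed $\ell^{-2}$ can cross a unit distance within its viscous lifetime $\ell^2$, and its energy $\ell^{d-4}$ is small exactly when $d\ge5$. We realize such vortices as thin rings. The expansion about a planar radial vortex, and the use of the center's velocity to meet the solvability conditions, follow Gallay and \v Sver\'ak \cite{GS} and Dolce and Gallay \cite{DoG}, who work in dimensions three and two.

We do not prove that $S$ has Hausdorff dimension less than $d-2$, nor that \eqref{adm} is optimal. We also do not know whether one can take $f=0$ in Theorem \ref{thm3}.

Section \ref{s2} sets up the notation. Theorems \ref{thm1} and \ref{thm2} are proved in three steps in Section \ref{s3}. Section \ref{s4}, which is independent of these, proves Theorem \ref{thm3}.

\section{Notation and Settings}\label{s2}

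For $z_0=(x_0,t_0)$ we use the centered cylinders
\[
Q(z_0,r)=B(x_0,r)\times(t_0-r^2,t_0+r^2),\qquad Q(r)=Q(0,r).
\]
They are the balls of the metric $\max\{|x-x_0|,|t-t_0|^{1/2}\}$. For a set $F$, let $F^r=\bigcup_{z\in F}Q(z,r)$, and define
\[
\cP^h(F)=\lim_{\rho\to0}\ \inf\Big\{\sum_ih(\rho_i):F\subset\bigcup_iQ(z_i,\rho_i),\ \rho_i<\rho\Big\}.
\]
The mean of $v$ over $B(x,r)$ is $[v]_{x,r}$. Components of vectors carry upper indices. Fix a radial $\eta\in C_0^\infty(B(1))$ with $\eta\ge0$ and $\int\eta=1$. We write $v_r=\eta_r*v$ for mollification in $x$ at scale $r$, and $v_0=v$.

Until the end of Section \ref{s3} we work in $\bR^4$. To treat Theorems \ref{thm1} and \ref{thm2} together, we allow a mollified drift. Let $u$ and $f$ be divergence-free fields on $Q(4)$, let $p\in L_{3/2}(Q(3))$, and put $b=u_\delta$ with $0\le\delta\le1$. We assume that in $Q(3)$
\begin{gather}
u_t+b\cdot\nabla u-\Delta u+\nabla p=f,\label{eqb}\\
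(\partial_t-\Delta)\frac{|u|^2}2+|\nabla u|^2+\nabla\cdot\Big(\frac{|u|^2}2b+pu\Big)\le f\cdot u.\label{leib}
\end{gather}
We also assume that, for some $K\ge1$ and $\gamma>0$, and all $z\in Q(3)$ and $r\le1$,
\begin{equation}\label{K}
\esssup_t\int_{B(4)}|u|^2\,dx+\int_{Q(4)}|\nabla u|^2\,dz\le K,\qquad\int_{Q(z,r)}|f|^2\,dz\le Kr^{2+\gamma}.
\end{equation}
Extend $u$ and $\nabla u$ by zero, and let $d\mu=|\nabla u|^2\,dz$. The letter $N$ denotes absolute constants unless otherwise stated.

Set
\[
A(r,z_0)=\frac1{r^2}\esssup_{|t-t_0|<r^2}\int_{B(x_0,r)}|u|^2\,dx,\qquad E(r,z_0)=\frac{\mu(Q(z_0,r))}{r^2}.
\]
From now on, the radii in $M$, $o$, $W$, $G$, and $e$ below are powers of $2$, and sums and suprema over radii are dyadic. Define
\[
M(r,z_0)^2=\max_{s\ge r}\frac rs\,(A+E)(s,z_0).
\]
We call $r$ \emph{dominant at $z_0$} if $M(r,z_0)^2=(A+E)(r,z_0)$. Directly from the definition, $M(r)^2\le Kr^{-2}$,
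\begin{equation}\label{M1}
\tfrac12M(2r)^2\le M(r)^2\le4M(2r)^2,
\end{equation}
and the left inequality is an equality if $r$ is not dominant. Since $Q(z,s)\subset Q(z_0,4s)$ for $z\in Q(z_0,2r)$ and $s\ge r$, we also have
\begin{equation}\label{M2}
M(r,z)\le8M(r,z_0)\qquad\text{for }z\in Q(z_0,2r).
\end{equation}

Finally, let $U=(u,b)$. For $z=(x,t)\in Q(2)$ and $r\le1/4$, put
\begin{gather*}
o_r(z)^2=\frac1{|B(r)|}\int_{B(x,r)}|U(y,t)-[U]_{x,r}(t)|^2\,dy,\qquad
W_r=\sum_{s\le r}o_s,\\
G_r=\sup_{s\le r}\frac{o_s^2}{s^2},\qquad
e_r=M(r)\frac{|u-u_r|^2}{r^2}+\frac{W_r^3}r .
\end{gather*}
In pointwise formulas such as the last one, $M(r)$ means $M(r,z)$.

\section{The proof of Theorems \ref{thm1} and \ref{thm2}}\label{s3}

\subsection{Step 1}
We first bound the energy flux of $u-u_r$ by $e_r$, and we sum $e_r$ over the scales. Let
\[
\cC_r=(b\cdot\nabla u)_r-b\cdot\nabla u_r .
\]

\begin{lemma}\label{point}
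Let $\delta\le r\le\rho\le1/4$. Almost everywhere in $Q(2)$,
\begin{gather}
W_r\le2rG_r^{1/2},\qquad W_r^3\le NrM(r)G_r,\qquad W_\rho\le W_r+NM(r)/r,\label{W}\\
|u-u_r|\le NW_r,\qquad|b|\le NW_r+NM(r)/r,\qquad|p-p_r|+r|\cC_r|\le NW_r^2 .\label{wq}
\end{gather}
Moreover, for every measurable $F\subset Q(2)$,
\begin{equation}\label{G}
e_r\le NM(r)G_r,\qquad\int_FG_r\,dz\le N\mu(F^{2r}).
\end{equation}
The inequality \eqref{leib} is not needed for this lemma.
\end{lemma}

\begin{proof}
For a.e.\ $t$ and $r\le s\le1/4$,
\[
\|U\|_{L_2(B(x,s))}\le2\|u\|_{L_2(B(x,2s))}\le Ns(s/r)^{1/2}M(r).
\]
Hence $o_s\le NM(r)(rs)^{-1/2}$ for $s\ge r$, while
\[
o_s\le\min\{sG_r^{1/2},\,NrM(r)s^{-2}\}\qquad\text{for }s\le r .
\]
Summing in $s$ gives \eqref{W}.

Since $|U_{s/2}-U_s|\le No_s$, we have $|U-U_r|\le NW_r$. Also $|b_r|\le NM(r)/r$. This proves the first two bounds in \eqref{wq}. The bound for $\cC_r$ follows from
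\[
\cC_r(x)=\int\nabla\eta_r(x-y)\cdot\big(b(y)-b(x)\big)\,\big(u(y)-[u]_{x,r}\big)\,dy .
\]
By Newton's theorem, $\eta_{1/2}-\eta=\Delta\zeta$ for some $\zeta\in C_0^\infty(B(1))$. As $u$, $b$, and $f$ are divergence free,
\[
-\Delta p=\partial_i\partial_j\big((b^i-[b^i]_{x,s})(u^j-[u^j]_{x,s})\big).
\]
Testing with $\zeta((x-\cdot)/s)$ gives $|p_{s/2}-p_s|\le No_s^2$, and therefore $|p-p_r|\le NW_r^2$.

The first bound in \eqref{G} follows from \eqref{W} and \eqref{wq}. By the Sobolev--Poincar\'e inequality, on $F$ the function $G_r^{2/3}$ is at most $N$ times the spatial maximal function of $1_{F^r}|\nabla U|^{4/3}$. The maximal theorem in $L_{3/2}$ and $\delta\le r$ give the second bound.
\end{proof}

\begin{lemma}\label{sum}
Let $\rho\le1/4$, and let $r$ run over consecutive dyadic radii in $[\delta,\rho]$. Suppose that the numbers $\Lambda(r)>0$ satisfy $\Lambda(r)\le\Lambda(r/2)\le\sqrt2\,\Lambda(r)$. Then for every measurable $F\subset Q(2)$,
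\[
\sum_r\int_F\frac{\Lambda(r)}{(\Lambda(r)+M(r))^2}\,e_r\,dz\le N\mu(F^{2\rho}).
\]
\end{lemma}

\begin{proof}
For the first term of $e_r$ we use $\Lambda M\le(\Lambda+M)^2$. Let $\Theta=\nabla\Delta^{-1}(\delta_0-\eta)$, where $\delta_0$ is the Dirac mass. Then $\Theta$ is integrable and supported in $B(1)$, and $|\hat\Theta(\xi)|\le N\min\{|\xi|,|\xi|^{-1}\}$. On $F$ we have
\[
r^{-1}(u-u_r)=r^{-4}\Theta^j(\cdot/r)*(1_{F^\rho}\partial_ju).
\]
Plancherel's theorem gives $\sum_r\int_Fr^{-2}|u-u_r|^2\le N\mu(F^\rho)$.

For the second term, fix a point at which $0<G:=G_\rho<\infty$, and put
\[
y_r=r^2G^{1/2},\qquad y_r'=\frac{W_\rho^3}{rG}.
\]
We have both $W_r^3/r\le8Gy_r$ and $W_r^3/r\le Gy_r'$. If $M(r)<y_r$, then \eqref{W} gives
\[
W_\rho^3\le NrM(r)G+NM(r)^3r^{-3}\le NrM(r)G .
\]
So for each $r$, either $y_r\le M(r)$ or $y'_r\le NM(r)$. Consequently
\[
\frac{\Lambda(r)}{(\Lambda(r)+M(r))^2}\,\frac{W_r^3}r\le NG\Big[\phi\Big(\frac{y_r}{\Lambda(r)}\Big)+\phi\Big(\frac{y'_r}{\Lambda(r)}\Big)\Big],\qquad\phi(y)=\frac y{(1+y)^2}.
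\]
When $r$ is halved, the first argument of $\phi$ decreases by a factor of at least $4$, and the second increases by a factor of at least $\sqrt2$. Thus the sum over $r$ is at most $NG$, and \eqref{G} completes the proof.
\end{proof}

\begin{lemma}\label{energy}
Let $\delta\le r\le1/4$, $w=u-u_r$, and $0\le\psi\in C_0^\infty(Q(2))$. For a.e.\ $t'$,
\begin{multline}\label{ew}
\int(|w|^2\psi)(x,t')\,dx+2\int_{t<t'}|\nabla w|^2\psi\,dz\\
\le\int_{t<t'}\Big\{|w|^2|\psi_t+\Delta\psi|+Ne_r(\psi+r|\nabla\psi|)+2|w||f-f_r|\psi\Big\}\,dz .
\end{multline}
\end{lemma}

\begin{proof}
The field $v=u_r$ is bounded together with its spatial derivatives, $v_t\in L_{3/2}(dt;L_\infty)$, and
\[
v_t+b\cdot\nabla v-\Delta v+\nabla p_r=f_r-\cC_r .
\]
We may therefore test \eqref{eqb} with $v\psi$, and the last equation with $u\psi$ and $v\psi$. This gives the local balance laws for $u\cdot v$ and $|v|^2/2$ as equalities. Subtracting the first from \eqref{leib} and adding the second, we obtain
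\[
(\partial_t-\Delta)\frac{|w|^2}2+|\nabla w|^2+\nabla\cdot\Big(\frac{|w|^2}2b+(p-p_r)w\Big)\le w\cdot(\cC_r+f-f_r).
\]
By \eqref{wq}, the flux is at most $Nre_r$ and $|w||\cC_r|\le Ne_r$.
\end{proof}

\subsection{Step 2}
Next we show that smallness of $M$ implies regularity, and that $e$ is large at the dominant scales where $M$ is not small. The first part is an $\epsilon$-regularity argument with the backward heat kernel, in the manner of \cite{CKN,DG}, followed by a Morrey space bootstrap as in \cite{Ku}.

\begin{lemma}\label{small}
There are an absolute constant $\epsilon_0>0$ and a radius $r_*=r_*(K)>0$ with the following property. If $z_0\in\overline{Q(1)}$, $\delta\le r\le r_*$, and $M(r,z_0)\le\epsilon_0$, then
\[
(A+E)(s,z)\le N(s/r)^{1/2}\qquad\text{for }z\in Q(z_0,r),\ \delta\le s\le r,\ s>0 .
\]
\end{lemma}

\begin{proof}
Let $z_1\in Q(z_0,r)$ and $\delta\le\rho\le r$, and write $M=M(\rho,z_1)$ and $w=u-u_\rho$. By \eqref{M2} and \eqref{G},
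\[
\int_{Q(z_1,\rho)}|w|^2\le N\rho^4M^2,\qquad\int_{Q(z_1,\rho)}e_\rho\le N\rho^2M^3 .
\]
For dyadic $\theta\le1/4$, use \eqref{ew} with $t'<t_1+\theta^2\rho^2$ and $\psi=\chi\Gamma$. Here $\Gamma$ is the backward heat kernel with pole $(x_1,t_1+2\theta^2\rho^2)$, and $\chi$ is a cutoff for $Q(z_1,\rho)$ equal to $1$ on $Q(z_1,\rho/2)$. Then $\psi\ge(\theta\rho)^{-4}/N$ on $Q(z_1,\theta\rho)$. For $t<t_1+\theta^2\rho^2$,
\[
\psi\le N(\theta\rho)^{-4},\qquad|\nabla\psi|\le N(\theta\rho)^{-5},\qquad|\psi_t+\Delta\psi|\le N\rho^{-6}.
\]
Since also $|u_\rho|+\rho|\nabla u_\rho|\le NM/\rho$ on $Q(z_1,\rho)$, we obtain
\[
(A+E)(\theta\rho,z_1)\le N\big(\theta^2M^2+\theta^{-3}M^3+\theta^{-2}K^{1/2}\rho M\big).
\]
Apply this with every dyadic factor between $\theta$ and $1/4$, and use Young's inequality and \eqref{M1}. The result is
\[
M(\theta\rho,z_1)^2\le N_0\big(\theta M^2+\theta^{-3}M^3+\theta^{-6}K\rho^2\big).
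\]
Choose $\theta$, then $\epsilon_0$, then $r_*$, so that each of
\[
N_0\theta,\qquad 8N_0\theta^{-3}\epsilon_0,\qquad N_0\theta^{-6}Kr_*^2(8\epsilon_0)^{-2}
\]
is at most $\theta^{1/2}/3$. By \eqref{M2} and induction, $M(\theta^jr,z_1)^2\le\theta^{j/2}(8\epsilon_0)^2$ as long as $\theta^{j-1}r\ge\delta$. The lemma follows.
\end{proof}

\begin{lemma}\label{bounded}
Let $\delta=0$, and assume \eqref{eqb} and \eqref{K}, but not necessarily \eqref{leib}. Let $z_0\in\overline{Q(1)}$. If $(A+E)(s,z)\le N_1s^{1/2}$ for all small $s$ and all $z$ near $z_0$, then $z_0$ is regular.
\end{lemma}

\begin{proof}
Here constants may depend on the solution. Fix a dyadic $r$ much smaller than the neighborhood in the hypothesis, and put $H=1+|u|^2+|p-p_r|$. We have $o_s\le Ns^{-3/4}$, so $W_r\le2sG_s^{1/2}+Ns^{-3/4}$ for $s\le r$. By \eqref{wq} and \eqref{G},
\begin{equation}\label{morrey}
s^{-6}\int_{Q(z,s)}H\le Ns^{-3/2}\qquad\text{for $z$ near $z_0$ and $s\le r$.}
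\end{equation}
The field $w=u-u_r$ solves $(\partial_t-\Delta)w=\nabla\cdot\Phi+f-f_r$ with $|\Phi|\le NH$. Let $I_j$ be convolution with $(|x|+|t|^{1/2})^{j-6}$, and let $Q''\Subset Q'$ be cylinders around $z_0$ inside the neighborhood. The heat kernel representation gives
\[
|u|\le N+NI_1(1_{Q'}H)+NI_2(1_{Q'}|f-f_r|)\qquad\text{in }Q''.
\]
The last term is bounded, by \eqref{K}. Let $\cM$ be the parabolic maximal operator. Splitting the kernel at distance $s$ and using \eqref{morrey}, we get
\[
I_1(1_{Q'}H)\le N\inf_{s>0}\big(s\,\cM(1_{Q'}H)+s^{-1/2}\big)\le N\big(\cM(1_{Q'}H)\big)^{1/3}.
\]
Hence $H\in L_m(Q')$, $m>1$, implies $u\in L_{3m}(Q'')$.

Now $p-p_r=-\partial_i\partial_j\Delta^{-1}(\delta_0-\eta_r)*(u^iu^j)$, and this is a Calder\'on--Zygmund operator whose kernel is supported in $B(r)$. So $H\in L_{3m/2}$ on a smaller cylinder. Starting from $m=3/2$, four such steps give $m>6$. Then $I_1(1_{Q'}H)$ is bounded, by H\"older's inequality.
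\end{proof}

\begin{lemma}\label{dom}
There is an absolute dyadic constant $R\ge4$ such that, after decreasing $r_*(K)$ so that in particular $20Rr_*\le1$, the following holds. Suppose that $r\in[\delta,r_*]$ is dominant at $z_0\in\overline{Q(1)}$ and that $M:=M(r,z_0)\ge\epsilon_0$. Then
\begin{equation}\label{d1}
r^2M^2\le N\int_{Q(z_0,2r)}e_{Rr}\,dz,\qquad r^2M\le N\mu(Q(z_0,4Rr)).
\end{equation}
\end{lemma}

\begin{proof}
On $Q(z_0,r)$, with $N$ independent of $R$,
\[
|u_{Rr}|+r|\nabla u_{Rr}|\le N(Rr)^{-2}\|u\|_{L_2(B(x_0,2Rr))}\le NR^{-1/2}M/r .
\]
So the quantity $(A+E)(r,z_0)$ formed with $u_{Rr}$ in place of $u$ is at most $NM^2/R$. Fix $R$ so that this is at most $M^2/4$. Since $r$ is dominant, the same quantity formed with $w=u-u_{Rr}$ is at least $M^2/4$.

Apply \eqref{ew}, with radius $Rr$, to a cutoff for $Q(z_0,2r)$ that equals $1$ on $Q(z_0,r)$. Young's inequality and \eqref{K} give
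\[
r^2M^2\le N\int_{Q(z_0,2r)}\big(r^{-2}|w|^2+e_{Rr}\big)\,dz+NKr^4 .
\]
The last term is absorbed if $r_*$ is small. By \eqref{M1} and \eqref{M2},
\begin{equation}\label{comp}
M/N\le M(Rr,z)\le NM\qquad\text{for }z\in Q(z_0,2r).
\end{equation}
As $M\ge\epsilon_0$, this implies $r^{-2}|w|^2\le Ne_{Rr}$, which proves the first inequality in \eqref{d1}. The second follows from the first, \eqref{G}, and \eqref{comp}.
\end{proof}

\subsection{Step 3}
We now iterate over blocks of scales. Write $r_k=2^{-k}$ and $g_k=g(r_k)$, and let
\[
S_n=\big\{z\in\overline{Q(1)}:M(r,z)\ge\epsilon_0\text{ for all dyadic }r\in[r_n,r_*]\big\}.
\]

\begin{proposition}\label{main}
Let $g$ be admissible and unbounded. Let $\sigma$ be a probability measure on $\overline{Q(1)}$ with $\sigma(Q(z,r))\le r^2g(r)$ for all $z$ and all $r\le1$. There is $n=n(K,g)$ such that $\sigma(S_n)\le1/2$ whenever $\delta\le r_n$.
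\end{proposition}

\begin{proof}
\emph{The blocks.} We shall choose a large absolute constant $L$, then $\tau_0=\tau_0(K)\ge1$, and then a large integer $k_0$ with $r_{k_0}\le r_*$. Put $\tau_i=2^{-i}\tau_0$. Suppose that $k_i$ is defined and that
\begin{equation}\label{go}
\tau_i\ge g_{k_i}^{-1/4}.
\end{equation}
Let $k_{i+1}$ be the least integer for which
\[
\sum_{k_i<k\le k_{i+1}}\frac1{\tau_i\sqrt{g_k}}\ge L .
\]
It exists by \eqref{adm}. Each term is at most $1$, so
\[
\sum_{k_0<k\le k_{i+1}}g_k^{-1/2}\le2(L+1)\tau_0 .
\]
By \eqref{adm} again, the increasing sequence $k_i$ is bounded. Thus \eqref{go} fails for a first index $I\ge1$. Set $n=k_I$. This number does not depend on the solution.

We shall construct Borel sets $S_n=F_0\supset F_1\supset\dots\supset F_I$ such that the numbers $\Pi_i=\mu(F_i^{4Rr_{k_i}})$ satisfy, for $i<I$,
\begin{gather}
\Pi_{i+1}\le2^{-8}\Pi_i,\label{a}\\
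\sigma(F_i\setminus F_{i+1})\le N\tau_i^{-2}\Pi_i+NKg_{k_i}^{-1},\label{b}\\
\sigma(F_{i+1})\le Ng_{k_{i+1}}\Pi_i .\label{c}
\end{gather}
These bounds suffice. Indeed $\Pi_i\le2^{-8i}K$, and \eqref{go} gives $g_{k_i}^{-1}\le\tau_ig_{k_0}^{-3/4}$ for $i<I$. Since \eqref{go} fails at $I$, we have $2^{-8I}\le g_n^{-2}$, so \eqref{c} gives $\sigma(F_I)\le NK/g_n$. Therefore
\[
\sigma(S_n)\le NK\big(\tau_0^{-2}+\tau_0g_{k_0}^{-3/4}\big),
\]
which is at most $1/2$ if $\tau_0$ and then $k_0$ are large.

\emph{One block.} Fix $i<I$ and write
\[
F=F_i,\quad j=k_i,\quad l=k_{i+1},\quad\Lambda_k=\tau_i\sqrt{g_k}.
\]
For $k\ge j$ we have $\Lambda_k\ge g_j^{1/4}\ge1$ and $\Lambda_k\le\Lambda_{k+1}\le\sqrt2\Lambda_k$. Sums over $k$ will run over $j<k\le l$. Let $D_k$ be the set of $z\in F$ at which $r_k$ is dominant. Split it into $D_k^-$, where $M(r_k,z)\le\Lambda_k$, and $D_k^+$, where $M(r_k,z)>\Lambda_k$. Put
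\[
\tilde e_k=\frac{\Lambda_k}{(\Lambda_k+M(Rr_k))^2}\,e_{Rr_k}.
\]
For $z\in D_k$, \eqref{d1} and \eqref{comp} give
\[
r_k^2\min\big\{M(r_k,z)^2/\Lambda_k,\ \Lambda_k\big\}\le N\int_{Q(z,2r_k)}\tilde e_k .
\]
On the other hand,
\[
\mu(Q(z,2r_k))\le8r_k^2M(r_k,z)^2,\qquad\sigma(Q(z,2r_k))\le4r_k^2\Lambda_k^2\tau_i^{-2}.
\]
Take a maximal $r_k$-separated subset of $D_k^\pm$. The cylinders of radius $2r_k$ around its points cover $(D_k^\pm)^{r_k}$, have bounded overlap, and lie in $F^{r_j}$. Summing over them and over $k$, and using Lemma \ref{sum} with $\rho=Rr_j$, we obtain
\begin{equation}\label{key}
\sum_k\frac{\mu\big((D_k^-)^{r_k}\big)+\tau_i^2\sigma(D_k^+)}{\Lambda_k}\le N\sum_k\int_{F^{r_j}}\tilde e_k\le N_1\Pi_i ,
\end{equation}
where $N_1$ is absolute. Define
\[
F_{i+1}=\Big\{z\in F:\ \sum_k\Lambda_k^{-1}1_{D_k^+}(z)\le1\ \text{ and }\ M(r_j,z)\le g_j^2\Big\}.
\]

\emph{Proof of \eqref{b}.} By \eqref{key}, the first condition removes $\sigma$-measure at most $N_1\tau_i^{-2}\Pi_i$. Suppose that $M(r_j,z)>g_j^2$. A radius $s\ge r_j$ attaining the maximum that defines $M(r_j,z)$ is dominant, and $M(s,z)>g_j^2$. If $k_0$ is large, then $s\le K^{1/2}g_j^{-2}\le r_*$. So \eqref{d1} gives
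\[
\sigma(Q(z,20Rs))\le Ns^2g_j\le Ng_j^{-1}\mu(Q(z,4Rs)).
\]
By Vitali's covering lemma, the second condition removes $\sigma$-measure at most $NK/g_j$.

\emph{Proof of \eqref{a} and \eqref{c}.} Let $z\in F_{i+1}$ and $j<m\le l$. Let $d_m$ be the number of $k\in(j,m]$ with $z\in D_k$. By \eqref{M1} and the remark following it,
\[
\epsilon_0^2\le M(r_m,z)^2\le4^{d_m}2^{-(m-j-d_m)}g_j^4 .
\]
If $k_0$ is large, then $\log_2(g_j^4/\epsilon_0^2)\le g_j^{1/4}\le\Lambda_j$, so $3d_m\ge m-j-\Lambda_j$. Since $\Lambda_k^{-1}$ is nonincreasing, summation by parts yields
\begin{equation}\label{many}
\sum_k\Lambda_k^{-1}1_{D_k}(z)\ge\frac13\Big(\sum_k\Lambda_k^{-1}-\frac{\Lambda_j}{\Lambda_{j+1}}\Big)\ge\frac{L-1}3 .
\end{equation}
Now let $z'\in Q(z,4Rr_l)$. Then $z'\in Q(z,r_k)$ for all but the last $\log_2(4R)$ values of $k$. By \eqref{many} and the definition of $F_{i+1}$,
\[
\sum_k\Lambda_k^{-1}1_{(D_k^-)^{r_k}}(z')\ge\frac{L-1}3-1-\log_2(4R)\ge2^8N_1 ,
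\]
where the last inequality fixes $L$. Integrating over $z'\in F_{i+1}^{4Rr_l}$ against $\mu$ and using \eqref{key}, we get \eqref{a}.

Finally, by \eqref{many}, each $z\in F_{i+1}$ lies in some $D_k$. For this $k$, \eqref{d1} gives
\[
\sigma(Q(z,20Rr_k))\le Ng_l\,\mu(Q(z,4Rr_k)).
\]
Vitali's lemma gives \eqref{c}.
\end{proof}

We shall use Frostman's lemma in the following form. If $F$ is compact and $\cP^h(F)>0$, then $F$ carries a probability measure $\sigma$ with $\sigma(Q(z,r))\le N(F,h)h(r)$ for $r\le1$. The dyadic proof in \cite[\S II]{Ca} applies verbatim to parabolic dyadic boxes.

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $g$ is unbounded, since otherwise we can replace it by $\log^2(e^4/r)$. The assertion is local. After a translation and a rescaling, the solution is defined near $\overline{Q(4)}$, and it suffices to show that $\cP^h(S\cap\overline{Q(1/2)})=0$. Applying the Helmholtz decomposition to a cutoff of $f$ and moving the gradient part into $p$, we may assume that $\nabla\cdot f=0$. This preserves \eqref{lei}. Suppose that the assertion fails, and let $\sigma$ be a Frostman measure on $S\cap\overline{Q(1/2)}$.

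If $d=4$, H\"older's inequality gives \eqref{K} with $\gamma=4-12/q>0$, where we assume without loss of generality that $q<\infty$. If $d=3$, we regard $(u,0)$ as a solution in four dimensions that is independent of $x^4$. Then \eqref{K} holds with $\gamma=4-10/q>0$, and we replace $\sigma$ by its product with Lebesgue measure on $\{|x^4|\le1/2\}$.

In both cases, after multiplying $g$ by a constant, Proposition \ref{main} applies with $\delta=0$. By Lemmas \ref{small} and \ref{bounded}, every singular point in $\overline{Q(1)}$ belongs to $S_n$. Hence $1=\sigma(S_n)\le1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use Leray's approximation; see \cite[Section 2.1]{Wu}. For $\delta_m\to0$ there are divergence-free solutions $(u^{(m)},p^{(m)})$ of \eqref{eqb} in $\bR^4\times(0,T)$, with $\delta=\delta_m$ and datum $a$. They are bounded in $(L_\infty L_2\cap L_2\dot W^1_2)\times L_{3/2}$. Their drifts are bounded functions, so \eqref{leib} holds with equality. Along a subsequence they converge weakly, and $u^{(m)}$ converges strongly in $L_{2,\rm loc}$, to a Leray--Hopf solution $(u,p)$.

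Localize and rescale as before, so that \eqref{K} holds uniformly in $m$. Suppose that $\sigma$ is a Frostman measure on $S\cap\overline{Q(1/2)}$. Take $n$ from Proposition \ref{main}, and let $S_n^{(m)}$ be the set $S_n$ for $u^{(m)}$.

Let $z_0\in\overline{Q(1)}$ lie outside $S_n^{(m)}$ for infinitely many $m$. Then for one dyadic $r\in[r_n,r_*]$, Lemma \ref{small} applies at $z_0$ to infinitely many $u^{(m)}$. Its conclusion passes to $u$, for all $0<s\le r$, by lower semicontinuity. By Lemma \ref{bounded}, $z_0$ is regular. Thus $S\cap\overline{Q(1)}\subset\liminf_mS_n^{(m)}$, and Fatou's lemma gives the contradiction $1\le\liminf_m\sigma(S^{(m)}_n)\le1/2$.
\end{proof}

\section{The proof of Theorem \ref{thm3}}\label{s4}

In this section $d\ge5$, $m=d-2$, and constants may depend on $d$. For $x=(x',x^d)$, put $X=(X_1,X_2)=(|x'|,x^d)$. Components in this half-plane carry lower indices, and $X^\perp=(-X_2,X_1)$.

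For a smooth function $\omega(X)$ with compact support in $\{X_1>0\}$, let $\cB\omega$ be the decaying divergence-free field $u=(u_1x'/|x'|,u_2)$ on $\bR^d$ with $\partial_1u_2-\partial_2u_1=\omega$. Suppose that
\begin{equation}\label{vort}
\omega_t+\nabla_X\cdot(\omega u)-\nu\big(\Delta_X\omega+m\,\partial_1(\omega/X_1)\big)=\varrho,\qquad u=\cB\omega .
\end{equation}
Then $u$ solves the Navier--Stokes equations with viscosity $\nu$, force $\cB\varrho$, and pressure $p=(-\Delta)^{-1}\partial_i\partial_j(u^iu^j)$. Indeed, the error in that equation is square integrable, curl free, and divergence free.

\subsection{Step 1}
We need two linear lemmas. Write $u(X)=\int\cK(X,Y)\omega(Y)\,dY$, and let $\cK_0(D)=D^\perp/(2\pi|D|^2)$.

\begin{lemma}\label{kernel}
For $1/2\le X_1\le2$ and $0<|D|\le1/4$, we have $\cK(X,X-D)=\cK_0(D)+\cR(X_1,D)$, where for all $j\ge0$ and some $c>0$,
\[
|\partial_{X_1}^j\cR|\le N_j\log(1/|D|),\qquad\cR_2\le N-c\log(1/|D|).
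\]
The component $\cR_1$ is odd in $D_2$, and $\cR_2$ is even in $D_2$.
\end{lemma}

\begin{proof}
Let $Y=X-D$ and $\lambda=|D|/\sqrt{X_1Y_1}$, and fix $e\in\bS^m$. The Biot--Savart law in $\bR^d$ is
\[
u^j=\frac{x^i}{|\bS^{d-1}||x|^d}*(\partial_iu^j-\partial_ju^i).
\]
In cylindrical coordinates it becomes
\[
\cK(X,Y)=\Big(\frac{Y_1}{X_1}\Big)^{m/2}\Big[\frac{D^\perp}{|D|^2}J_0(\lambda)-\frac{J_1(\lambda)}{2X_1}(0,1)\Big],
\]
where
\[
(J_0,J_1)(\lambda)=\frac1{|\bS^{d-1}|}\int_{\bS^m}\frac{\big(\lambda^2\,e\cdot\theta,\ |e-\theta|^2\big)}{(\lambda^2+|e-\theta|^2)^{d/2}}\,d\theta .
\]
Near $e$, take coordinates $v\in\bR^m$ with $|v|=|e-\theta|$. Then $e\cdot\theta\,d\theta=(1+O(|v|^2))\,dv$, and
\[
\frac1{|\bS^{d-1}|}\int_{\bR^m}\frac{\lambda^2\,dv}{(\lambda^2+|v|^2)^{d/2}}=\frac1{2\pi}.
\]
Applying $(\lambda\partial_\lambda)^j$ multiplies each integrand by a bounded factor. It follows that $(\lambda\partial_\lambda)^j(J_0-\frac1{2\pi})=O(\lambda)$, that $(\lambda\partial_\lambda)^jJ_1=O(\log(2/\lambda))$, and that $J_1\ge c\log(2/\lambda)$. Finally, $(Y_1/X_1)^{m/2}-1$ and its $X_1$-derivatives are $O(|D|)$.
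\end{proof}

Fix a radial $\xi_0\in C_0^\infty(\bR^2)$ supported in the unit disk, with $\xi_0\ge0$, $\xi_0(0)>0$, and $\int\xi_0=1$. The linearized planar Euler operator is
\[
\cA\zeta=(\cK_0*\xi_0)\cdot\nabla\zeta+(\cK_0*\zeta)\cdot\nabla\xi_0 .
\]
It annihilates radial functions and reverses parity in $y_2$. Let $\cD_0$ be the space of smooth functions on $\bR^2$ that vanish for $|y|\ge1$ and have zero mean on every circle $|y|=\rho$.

\begin{lemma}\label{solve}
There is a continuous linear map $\varphi\mapsto(\zeta,V)$ from $\cD_0$ to $\cD_0\times\bR^2$ such that
\[
\cA\zeta-V\cdot\nabla\xi_0=\varphi .
\]
If $\varphi$ is odd in $y_2$, we may take $\zeta$ even and $V_1=0$. If $\varphi$ is even, we may take $\zeta$ odd and $V_2=0$.
\end{lemma}

\begin{proof}
Write $\cK_0*\xi_0=\alpha y^\perp$ and $\nabla\xi_0=\beta y$, where $\alpha>0$ and $\beta$ are smooth and radial. In polar coordinates $(\rho,\theta)$,
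\[
\cA\zeta=\partial_\theta(\alpha\zeta-\beta\Delta^{-1}\zeta).
\]
The operator $\partial_\theta$ has a continuous inverse on $\cD_0$, obtained by averaging rotations with the weight $\theta$. So it suffices to find $\zeta$ and $c\in\bR^2$ with
\begin{equation}\label{fred}
\zeta-\frac\beta\alpha\big(\Delta^{-1}\zeta+c\cdot y\big)=\frac1\alpha\,\partial_\theta^{-1}\varphi,\qquad\int y\zeta\,dy=0,
\end{equation}
and to put $V=(c_2,-c_1)$. For $\zeta$ in $L_2$ of the disk with zero circular means, the left sides define a compact perturbation of the identity in $(\zeta,c)$. We check that it is injective.

For an element of the kernel, $\phi=\Delta^{-1}\zeta+c\cdot y$ solves $\Delta\phi=(\beta/\alpha)\phi$ in $\bR^2$. So does $\alpha y_1=\partial_1\Delta^{-1}\xi_0$. Let $\phi_n(\rho)$, $n\ne0$, be the Fourier coefficients of $\phi$. Then $v=\phi_n/(\rho\alpha)$ satisfies
\[
(\rho^3\alpha^2v')'=(n^2-1)\rho\alpha^2v .
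\]
For $|n|\ge2$, $v$ tends to zero at $0$ and at $\infty$, so $v=0$ by the maximum principle. For $|n|=1$, $v$ is bounded near $0$ and hence constant. Thus $\phi=\alpha\,c'\cdot y$ for some $c'\in\bR^2$. This function decays, so $c=0$ and $\zeta=c'\cdot\nabla\xi_0$. The moment condition gives $c'=0$.

Therefore \eqref{fred} is uniquely solvable. The equation holds on all of $\bR^2$, so elliptic regularity gives $\zeta\in\cD_0$, with bounds in every $C^k$. The last assertions follow by taking even and odd parts.
\end{proof}

\subsection{Step 2}
We construct a ring that solves \eqref{vort} up to an error of arbitrarily high order. For small $\epsilon>0$, let $\kappa=\epsilon^{23}$ and $\nu=\kappa\epsilon=\epsilon^{24}$. On the interval $|t|\le\epsilon^{-21}$ we look for
\[
\omega(X,t)=\epsilon^{-2}\xi(y,s),\qquad y=\frac{X-\bar X(t)}\epsilon,\qquad s=\frac{\kappa t}{\epsilon^2}\in[-1,1],
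\]
where
\[
\bar X(0)=(1,0),\qquad\epsilon\frac{d\bar X}{dt}=(\kappa V_1(s),V_2(s)).
\]
In particular $\bar X_1=1+\epsilon\int_0^sV_1$. The profile $\xi$ will belong to the space $\cD$ of smooth functions on $\bR^2\times[-1,1]$ that vanish for $|y|\ge1$. Define
\begin{align*}
\cU a&=\cK_0*a+\epsilon\int\cR(\bar X_1+\epsilon y_1,\epsilon y')\,a(y-y')\,dy',\qquad\cN(a,a')=\nabla\cdot(a'\,\cU a),\\
\cT a&=\partial_sa-V_1\partial_1a-\epsilon\Delta a-m\epsilon^2\partial_1\big(a/(\bar X_1+\epsilon y_1)\big).
\end{align*}
Then \eqref{vort} reads $\epsilon^4\varrho=\kappa\cT\xi-V_2\partial_2\xi+\cN(\xi,\xi)$.

Take $\xi=a+\kappa\zeta_2$ and $a=\xi_0+\zeta_1$, where $\zeta_1\in\cD$ is even and $\zeta_2\in\cD$ is odd in $y_2$. Then $\epsilon^4\varrho=\cF_1+\kappa\cF_2$, where
\begin{align*}
\cF_1&=\cN(a,a)-V_2\partial_2a+\kappa^2\big(\cT\zeta_2+\cN(\zeta_2,\zeta_2)\big),\\
\cF_2&=\cT a+\cN(a,\zeta_2)+\cN(\zeta_2,a)-V_2\partial_2\zeta_2 .
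\end{align*}
By Lemma \ref{kernel}, $\cF_1$ is odd and $\cF_2$ is even in $y_2$. Our unknown is $\sw=(\zeta_1,\zeta_2,V)$. Below, a function of $(y,s)$ is called $O(\epsilon^\gamma)$ if each of its $C^k$ norms is $O(\epsilon^\gamma)$ as $\epsilon\to0$.

\begin{lemma}\label{ring}
For each $n$ there is $\sw=O(\epsilon^{1/2})$ such that $(\cF_1,\cF_2)=O(\epsilon^{(n+1)/2})$. If $n\ge60$ and $\epsilon$ is small, then $|\bar X_2(t)|\ge|t|/2-1$.
\end{lemma}

\begin{proof}
Write $(\cF_1,\cF_2)=\cL\sw+\cE(\sw)$, where
\[
\cL\sw=\big(\cA\zeta_1-V_2\partial_2\xi_0,\ \ \partial_s\zeta_1+\cA\zeta_2-V_1\partial_1\xi_0\big).
\]
The operator $\cL$ is independent of $\epsilon$ and has a continuous linear right inverse $\cL^{-1}$. To see this, let $\varphi_1\in\cD$ be odd and $\varphi_2\in\cD$ even, and let $\bar\varphi_2$ be the circular mean of $\varphi_2$. An odd function has zero circular means. So Lemma \ref{solve} allows us to solve successively, for each $s$,
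\[
\cA\zeta'-V_2\partial_2\xi_0=\varphi_1,\qquad\cA\zeta_2-V_1\partial_1\xi_0=\varphi_2-\bar\varphi_2-\partial_s\zeta' .
\]
With $\zeta_1=\zeta'+\int_0^s\bar\varphi_2$, we get $\cL\sw=(\varphi_1,\varphi_2)$.

Since $(\cK_0*\xi_0)\cdot\nabla\xi_0=0$, each term of $\cE$ either is quadratic in $\sw$, or contains a factor $\epsilon$, $\kappa^2$, or $\cU-\cK_0*$. By Lemma \ref{kernel}, the last operator is $O(\epsilon\log(1/\epsilon))$ in every $C^k$ norm on $|y|\le1$, and so are its derivatives with respect to $\bar X_1$. Hence $\cE(0)=O(\epsilon^{1/2})$. Moreover, if $\sw,\sw'=O(\epsilon^{1/2})$ and $\sw-\sw'=O(\epsilon^\gamma)$, then
\[
\cE(\sw)-\cE(\sw')=O(\epsilon^{\gamma+1/2}).
\]
Set $\sw_0=0$ and $\sw_{j+1}=-\cL^{-1}\cE(\sw_j)$. By induction, $\sw_{j+1}-\sw_j=O(\epsilon^{(j+1)/2})$. The loss of derivatives is harmless, because we take finitely many steps in $C^\infty$. For $\sw=\sw_n$ we obtain $(\cF_1,\cF_2)=\cL(\sw_n-\sw_{n+1})$, which proves the first assertion.

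For the second, let $P(t)=\int X_2\omega\,dX$. The viscous terms in \eqref{vort} do not contribute to $P'$, so
\[
P'=\int u_2\omega\,dX+\int X_2\varrho\,dX .
\]
On the support, $|X_2|\le\epsilon^{-22}$, so the last integral tends to zero if $n\ge60$. In the first integral the odd kernel $\cK_0$ drops out. Since $\xi=\xi_0+O(\epsilon^{1/2})$, Lemma \ref{kernel} gives $P'\le N-c\log(1/\epsilon)\le-1$. Finally, $P=(1+O(\epsilon^{1/2}))\bar X_2+O(\epsilon)$ and $\bar X_2(0)=0$.
\end{proof}

\subsection{Step 3}
We rescale the ring, switch it on and off while it is far away, and add up infinitely many copies.

\begin{proposition}\label{pulse}
Let $B\subset\bR^d$ be a ball, $x_0\in B$, $J$ an open interval, and $k\ge1$. There is a smooth solution $(u,p,f)$ of \eqref{ns} on $\overline B\times\bR$, with time support in $J$, such that the norm \eqref{norm} over $B\times J$ is at most $1/k$, and $|u|\ge k$ at some point of $B(x_0,1/k)\times J$.
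\end{proposition}

\begin{proof}
We may assume that $x_0=0$ and $0\in J$. Take the ring $u$ of Lemma \ref{ring}, with its pressure $p$ and force $f=\cB\varrho$. Its vorticity is at most $N\epsilon^{-2}$ and is supported within distance $2$ of $\bar x(t)=(0,\bar X_2(t))$. Hence
\begin{equation}\label{far}
|u(x,t)|\le N\epsilon^{-2}(1+|x-\bar x(t)|)^{1-d},\qquad\|\nabla u(t)\|_{L_2}\le N\epsilon^{-2}.
\end{equation}
The circulation around the circle $|X-\bar X|=\epsilon$ tends to $1$, so $|u(x,0)|\ge1$ at some point with $|x|\le2$. Put
\[
(\tilde u,\tilde p,\tilde f)(x,t)=(\epsilon^{-44}u,\ \epsilon^{-88}p,\ \epsilon^{-108}f)(\epsilon^{-20}x,\epsilon^{-64}t),\qquad|t|\le\epsilon^{43}.
\]
This solves \eqref{ns} in $\bR^d$, since the new viscosity is $\nu\epsilon^{-44}\epsilon^{20}=1$. By \eqref{far} and the Calder\'on--Zygmund estimate,
\begin{gather*}
\sup_t\int|\tilde u|^2\,dx\le N\epsilon^{20d-92},\qquad\int|\nabla\tilde u|^2\,dz\le N\epsilon^{20d-89},\\
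\int\big(|\tilde u|^3+|\tilde p|^{3/2}\big)\,dz\le N\epsilon^{20d-95}.
\end{gather*}
All three exponents are positive because $d\ge5$. Each derivative of $\tilde f$ costs a fixed power of $\epsilon$. So we can fix $n=n(k)$ in Lemma \ref{ring} such that $\|\tilde f\|_{C^k}=O(\epsilon^{43k+1})$. Also $|\tilde u(x,0)|\ge\epsilon^{-44}$ at some point with $|x|\le2\epsilon^{20}$.

For $\epsilon^{43}/2\le|t|\le\epsilon^{43}$, Lemma \ref{ring} shows that the rescaled ring is at distance at least $1/(5\epsilon)$ from $B$. At these times $\tilde u=\nabla\varphi$ in $B$, where we normalize $\varphi(0,t)=0$. By \eqref{far},
\[
|\varphi|\le N(B)\,\epsilon^{21(d-1)-46}\le N(B)\,\epsilon^{38}.
\]
Let $\chi(t)$ be a cutoff at scale $\epsilon^{43}$, supported in $|t|<\epsilon^{43}$ and equal to $1$ near $|t|\le\epsilon^{43}/2$. Where $\chi\ne1$, we have $\tilde u\cdot\nabla\tilde u=\nabla|\tilde u|^2/2$ in $B$. Therefore $\chi\tilde u$ solves \eqref{ns} on $\overline B\times\bR$ with force $\chi\tilde f$ and pressure
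\[
\chi\tilde p-\chi'\varphi+\tfrac12(\chi-\chi^2)|\tilde u|^2 .
\]
Here $\|\chi\tilde f\|_{C^k}=O(\epsilon)$ and $\int|\chi'\varphi|^{3/2}\,dz=O(\epsilon^{43-15/2})$. It remains to take $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $B\supset\Omega$ be a ball. Choose a sequence $(x_j,t_j)\in\Omega\times Z$ that accumulates at every point of $\Omega\times Z$. Since $Z$ is nowhere dense, we can choose inductively open intervals $J_j\subset(t_j-1/j,t_j+1/j)$ whose closures are pairwise disjoint and lie in $(0,T)\setminus Z$. Apply Proposition \ref{pulse} with $x_j$, $J_j$, and $k_j=2^{j+j_0}$, where $j_0$ is large. Let $(u,p,f)$ be the sum of the resulting solutions.

The time supports are disjoint, so each partial sum is a smooth solution and satisfies \eqref{lei} with equality. The series converges in the norm \eqref{norm} for every $k$. Hence $f\in C^\infty(\overline{Q_T})$, and $(u,p)$ is a suitable weak solution with equality in \eqref{lei}. For given $k$, its norm \eqref{norm} is at most $2^{-j_0}$ once $2^{j_0}\ge k$. Outside $\Omega\times Z$ the sum is locally finite, so $u$ is smooth there. In every neighborhood of a point of $\Omega\times Z$, $u$ is essentially unbounded. Thus $S=\Omega\times Z$.
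\end{proof}

\end{document}
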